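\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{Conjecture}[theorem]{Conjecture}
\newcommand{\qed}[1]{\nopagebreak[4]\begin{flushright}\fbox{#1}\end{flushright}\pagebreak[2]}
\newcommand{\proof}{\noindent{\bf Proof}\par}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cX}{{\cal X}}
\newcommand{\del}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Homotopy rigidity of the boundaries of deformation spaces of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

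\begin{abstract}
Let $B$ be a Bers slice of complex dimension at least two. We show that a homotopy of $\overline B$ which starts at the identity cannot move any point of $\del B$. Hence Bers' compactification of Teichm\"uller space is not contractible and does not have the homotopy type of a CW complex. These two conclusions also hold for $AH(\pi_1(N))$, and for the closure of each component of its interior, whenever $N$ has a boundary component of genus at least two. We also show that a Bers slice self-bumps on a dense open subset of every quasiconformal class in its boundary that is not a single point.
\end{abstract}

\section{Introduction}

Let $N$ be a compact, orientable, hyperbolizable 3-manifold, and let $AH(\pi_1(N))$ be the space of conjugacy classes of discrete, faithful representations of $\pi_1(N)$ in $PSL_2(\cx)$. If $\del N$ is incompressible, each component $B$ of the interior of this space is an open cell. So is each Bers slice, whose closure is Bers' compactification of Teichm\"uller space \cite{Bers}. This paper concerns the way in which $\del B$ is attached to $B$.

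One says that $B$ {\em self-bumps} at $\rho\in\del B$ if all sufficiently small neighborhoods of $\rho$ meet $B$ in a disconnected set. Building on work of Anderson and Canary \cite{AC} and McMullen \cite{McCE}, Bromberg and Holt \cite{BH} found self-bumping whenever $N$ contains a primitive essential annulus not homotopic into a boundary torus. It follows that $\overline B$ is not a manifold. Bromberg \cite{BrPT} and Magid \cite{Magid} later showed that spaces of Kleinian surface groups are not locally connected. These results concern special points, and they leave room for the hope that $\overline B$ is as good as a closed cell up to homotopy. We prove that, on the contrary, the boundary cannot be deformed at all.

\medskip
\noindent{\bf Theorem \ref{rigid}} {\em Let $B$ and $Z$ be one of the following:
\begin{enumerate}
\item $B$ is a Bers slice of complex dimension at least two, and $Z=\overline B$.
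\item $B$ is a component of the interior of $Z=AH(\pi_1(N))$, where $N$ has a boundary component of genus at least two.
\end{enumerate}
Let $V$ be open in $\overline B$ and let $H_t:V\longrightarrow Z$ be a homotopy with $H_0$ the inclusion. Then $H_t(\rho)=\rho$ for all $t$ and all $\rho\in V$ which are limits of maximal cusps in $\del B$.}
\medskip

Maximal cusps are dense in the boundary of a Bers slice \cite{McCusps}. In the second case they are dense in $\del B$ if the manifolds in $B$ have connected conformal boundary \cite{CCHS}, as Schottky manifolds do. In these situations the whole boundary is fixed. In every case neither $\overline B$ nor $Z$ is contractible, or even homotopy equivalent to a CW complex (Corollary \ref{nocw}). The restriction on the dimension is sharp, since the closure of a one-dimensional Bers slice is a disk \cite{Minsky}.

Bromberg and Holt ended their paper by asking, in the form of a conjecture, exactly where self-bumping occurs. Brock, Bromberg, Canary and Minsky \cite{BBCM} proved that a Bers slice of a closed surface does not self-bump at a quasiconformally rigid point. Our second result is the converse, up to quasiconformal deformation. For $\rho$ in the boundary of a Bers slice, let $QD(\rho)$ be the set of quasiconformal deformations of $\rho$ that are conformal on the invariant component of the domain of discontinuity.

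\medskip
\noindent{\bf Theorem \ref{bersbump}} {\em Let $B$ be a Bers slice and $\rho\in\del B$. If $QD(\rho)$ is not a single point, then it has a dense open subset at each point of which $B$ self-bumps and $\overline B$ is not locally connected.}
\medskip

Theorem \ref{ahbump} gives the same conclusion for the geometrically finite classes on the boundary of $AH(\pi_1(N))$ when the conformal boundary is connected. Thus self-bumping is the typical behavior at a non-rigid cusp, even if $N$ is acylindrical, where the conjecture of \cite{BH} predicts none. The failure of local connectivity at some point was conjectured in \cite{BrPT} and \cite{BBCM}.

Here is an outline of the proof of Theorem \ref{rigid} for a Bers slice of dimension two. Let $p$ be a maximal cusp with parabolic curves $c$ and $d$. Near $p$ we use the functions $w_c$ and $w_d$, where $w$ is $2\pi i$ divided by the complex length. Where both are large and near the real axis, $\overline B$ is close to a translate of the closure of a Maskit slice, which is a $\Z^2$-periodic subset of $\cx^2$. In this set we find two small protrusions. On one of them $\Re w_d$ has a local maximum, on the other it has a local minimum, and $w_d$ takes a common value near the two tips. We call such a pair a {\em trap}.

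Twisting about $c$ gives two sequences of protrusions, and both collapse onto the locus where $c$ is parabolic. Points near their tips converge to a single representation $\sigma$. During a homotopy these points must follow the track of $\sigma$. The first sequence can leave its protrusions only if $\Re w_d$ decreases, and the second only if it increases, so neither can leave. Therefore $\sigma$ can hardly move. Twisting about $d$ gives such points $\sigma$ converging to $p$, so $p$ does not move at all.

Most of the work is in finding a trap, since the shape of the Maskit slice is not known explicitly. The Maskit slice has maximal cusps of its own, and so it contains small, nearly affine copies of Maskit slices. We show that on a suitable copy a given holomorphic function looks like any linear function we please. It is then enough to find a local maximum for a single linear function. We do this at a maximal cusp where all but one of the cusps are very wide.

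Several ingredients come from earlier work. Describing a neighborhood of a cusp by rank two extensions and Dehn filling is due to Bromberg \cite{BrPT}, and was developed further by Magid \cite{Magid}; see also \cite{KT} and \cite{Ito}. It is also Bromberg's idea that a bounded piece of a periodic set destroys local connectivity. For one-dimensional slices, Miyachi \cite{Miyachi} determined the shape of the boundary at a cusp, and Goodman \cite{Goodman} accumulated rotation along nested cusps to show that the boundary spirals. Our Lemma \ref{turn} applies that idea to one coordinate at a time. Unlike the constructions of \cite{BH}, \cite{BrPT} and \cite{Magid}, ours involves no wrapping, which is why it needs no essential annulus.

\section{Preliminaries}\label{prelim}

Let $(N,Q)$ be an oriented pared manifold. Let $R(N,Q)$ be the space of conjugacy classes of representations of $\pi_1(N)$ in $PSL_2(\cx)$ that are parabolic on $Q$. Fix a union $S$ of components of $\del N-Q$, and let $n$ be the complex dimension of the Teichm\"uller space $\cT(S)$. For a multicurve $C\subset S$, let $GF(C)\subset R(N,Q)$ be the set of geometrically finite uniformizations of the oriented manifold $N$ whose parabolic locus is exactly $Q\cup C$.

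If $\rho(c)$ is close to a parabolic, its complex length $L$ is small and defined up to sign. We set
$$z_c(\rho)=-L^2/4\pi^2 .$$
This function is holomorphic, and at a parabolic $dz_c$ is a non-zero real multiple of $d\tr^2\rho(c)$. We use the following standard facts (see \cite[Chapter 8]{Kapovich}).

\begin{theorem}\label{coords}
Near $\sigma\in GF(C)$, the space $R(N,Q)$ is a complex manifold with the dimension of $\cT(\del N-Q)$. The functions $z_c$, $c\in C$, have independent differentials, and their common zero set is a neighborhood of $\sigma$ in $GF(C)$. The conformal boundary gives local holomorphic coordinates on $GF(C)$.
\end{theorem}

A {\em slice} is an $n$-dimensional complex submanifold $\cX$ of $R(N,Q)$. We write $\cA$ for the set of discrete, faithful representations in $\cX$, which is closed \cite{Jorgensen}, and $B$ for the open set $\cX\cap GF(\emptyset)$. A {\em maximal cusp} of $\cX$ is a point $p\in\cX\cap GF(P)$, with $P$ a pants decomposition of $S$, at which the $z_c$, $c\in P$, are local coordinates on $\cX$. There are three main examples.

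\medskip
{\em The whole deformation space.} Here $Q$ consists of the boundary tori, $S$ is the rest of $\del N$, and $\cX$ is open in $R(N,Q)$. Any component of the interior of $AH(\pi_1(N))$ is $B$ for a suitable choice of $N$ in its homotopy type. Maximal cusps exist: take a pants decomposition that meets every essential annulus, and meets every essential disk at least three times (see \cite{BOplis}). Every maximally cusped group in $\overline B$ uniformizes $N$ itself, since there is no bumping at such a group \cite[Theorem 1.2]{BBCM}.

\medskip
{\em Bers slices.} Here $N=S\times I$, the punctures of $S$ are parabolic, and $S$ is the top of $N$. Fix a conformal structure $X$ on the bottom. The slice $\cX$ consists of the holonomies of the projective structures on $X$ given by a large ball of bounded quadratic differentials. In this case alone we shrink $B$, keeping only the groups whose bottom conformal boundary is the given projective structure.

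The holonomy map on the space of all projective structures is a local biholomorphism. So near a point of $GF(C)\cap\overline B$, the slice is a level set of a holomorphic extension of the bottom conformal structure. By Theorem \ref{coords} the $z_c$ remain independent on $\cX$. In particular the usual maximal cusps of $\del B$ are maximal cusps in our sense.

\medskip
{\em Maskit slices.} Let $S$ be connected and let $P$ be a pants decomposition. For $\mu\in\cx^P$, Kra's plumbing construction \cite{Kra} assembles a representation $\rho_\mu$ of $\pi_1(S)$ from thrice-punctured sphere groups. At $c\in P$, one of the two adjacent groups is in a standard position, acting on the upper half-plane $\U$ with $c$ as $\zeta\mapsto\zeta+1$. The other is conjugated from its standard position by $\zeta\mapsto\mu_c-\zeta$. Traces are polynomials in $\mu$.

The $\rho_\mu$ with $\mu\in\U^P$ form a slice for $S\times I$ with $P$ parabolic on the bottom. For this slice we write $\cM_P$ for $B$ and $K_P$ for $\cA$. Both are invariant under translation by $\Z^P$, which acts by Dehn twists.

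The set $\cM_P$ is dense in $K_P$. Indeed, if $\rho_\mu$ is discrete and faithful, each $c\in P$ is a cusp on the top or on the bottom. The side can be read off from the subgroup carried by the component of $S-(P-c)$ containing $c$, and there it is given by the sign of $\Im\mu_c$. So for $\mu\in K_P$ all of these cusps are on the bottom, and the density theorem \cite{BCM} applies. If $S$ is disconnected, $\cM_P$ and $K_P$ denote the products over its components.

\medskip
We next recall Bromberg's extensions \cite{BrPT}. Let $\sigma\in GF(C')$ and $C\subset C'$. Push $C$ into the interior of $N$ and remove it, obtaining $\hat N$. Then $\hat N$ contains an inner copy of $N$, its boundary contains an outer copy of $S$, and
$$\pi_1(\hat N)=\langle\,\pi_1(N),\ t_c\ (c\in C)\mid [c,t_c]\,\rangle .$$
For $\omega\in\cx^C$, extend $\sigma$ to a representation $\sigma_\omega$ of $\pi_1(\hat N)$ as follows. When $\sigma(c)$ is normalized to be $\zeta\mapsto\zeta+1$, we let $\sigma_\omega(t_c)$ be $\zeta\mapsto\zeta+\omega_c$. In this normalization the limit set of $\sigma$ lies in a horizontal strip. The height $T_c(\sigma)$ of the smallest such strip is the {\em width} of the cusp. If all the $\Im\omega_c$ are large, Maskit's combination theorems \cite{Maskit} show that $\sigma_\omega$ is a geometrically finite uniformization of $\hat N$.

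For $k\in\Z^C$, Dehn filling $\hat N$ along the slopes $t_cc^{k_c}$ gives back $N$. The induced map $\pi_k:\pi_1(\hat N)\longrightarrow\pi_1(N)$ is the identity on $\pi_1(N)$ and sends $t_c$ to $c^{-k_c}$. A multicurve $E$ on the outer copy of $S$ becomes a multicurve $E_k\subset S$, obtained by twisting $k_c$ times about each $c$.

\begin{lemma}\label{limit}
Suppose that $\rho_j\to\sigma$ in $R(N,Q)$ and
$$z_c(\rho_j)=(\omega_{j,c}+k_{j,c})^{-2}\qquad(c\in C),$$
where $k_j\in\Z^C$ and $\omega_j\to\omega$. Then $\rho_j\circ\pi_{k_j}\to\sigma_\omega$. If the $\rho_j$ are discrete and faithful, so is $\sigma_\omega$.
\end{lemma}

\proof
Write $\rho_j(c)=\exp A_j$, where $A_j$ converges to the nilpotent logarithm $A$ of $\sigma(c)$. The hypothesis says that $\exp((\omega_{j,c}+k_{j,c})A_j)$ is trivial in $PSL_2(\cx)$. So
$$\rho_j(c)^{-k_{j,c}}=\exp(\omega_{j,c}A_j)\to\exp(\omega_cA),$$
which is the first claim.

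Choose $\omega'$ with $\sigma_{\omega'}$ faithful. By Theorem \ref{coords} there are $\rho'_j\to\sigma$ with $z_c(\rho_j')=(\omega'_c+k_{j,c})^{-2}$. Since $\rho'_j\circ\pi_{k_j}\to\sigma_{\omega'}$, each non-trivial element of $\pi_1(\hat N)$ survives under $\pi_{k_j}$ for large $j$. By J\o rgensen's inequality, some neighborhood of the identity meets all the groups $\rho_j(\pi_1(N))$ trivially. Hence $\sigma_\omega$ is discrete and faithful.
\qed{proof of Lemma \ref{limit}}

The hypothesis of Lemma \ref{limit} is Thurston's surgery equation for the slopes $t_cc^{k_{j,c}}$. We use the Dehn surgery theorem in the form which says that solutions of this equation near the complete structure are the holonomies of the filled manifolds. See \cite{BO}, \cite{Comar} and \cite{BrDehn}, and also \cite{BrPT} and \cite{Magid} for the case with rank one cusps.

\begin{theorem}[Hyperbolic Dehn surgery]\label{fill}
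In Lemma \ref{limit}, suppose that $\sigma_\omega$ is a geometrically finite uniformization of $\hat N$ whose parabolic locus consists of $Q$, the new tori and a multicurve $E$ on the outer copy of $S$. Suppose that $\rho_j$ is parabolic on $E_{k_j}$. Then $\rho_j\in GF(E_{k_j})$ for large $j$, and the projective structures on the conformal boundaries converge to that of $\sigma_\omega$.
\end{theorem}

In the case of a Bers slice, the last clause and the local injectivity of the holonomy map show that if $\sigma\in\overline B$ and $\rho_j\in\cX$, then the bottom conformal boundary of $\rho_j$ is its projective structure on $X$. So when $E$ is empty, $\rho_j$ lies in the Bers slice itself.

Finally, suppose that the components of $S-C$ carry quasifuchsian subgroups of $\sigma\in GF(C)$. The restriction of $\sigma_\omega$ to the outer copy of $S$ is assembled from these subgroups. Up to an additive constant, $\omega_c$ is the translation by which the two subgroups meeting along $c$ are displaced. Maskit's combination theorems give the following.

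\begin{theorem}[\cite{Maskit}]\label{glue}
If this restriction is a geometrically finite uniformization of $S\times I$, with $C$ parabolic on the bottom and $E$ on the top, then $\sigma_\omega$ uniformizes $\hat N$ as in Theorem \ref{fill}.
\end{theorem}

In particular, at a maximal cusp $p$ with pants decomposition $P$ there is $\tau\in\cx^P$, with $\Im\tau_c=T_c(p)$, such that $p_{\tau+\mu}$ restricts to $\rho_\mu$ on the outer surface. In this case Theorem \ref{glue} simply glues convex cores along totally geodesic pairs of pants.

\section{Twists and turns}\label{twists}

Let $p$ be a maximal cusp of a slice $\cX$, with pants decomposition $P$. A {\em magnification} at $p$ is a sequence of holomorphic embeddings $\theta_j$ into $\cX$, defined on open sets exhausting $\U^P$ and converging locally uniformly to $p$, with the following properties.
\begin{enumerate}
\item[(M1)] Each compact subset of $\U^P-K_P$ is mapped into $\cX-\cA$ for large $j$.
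\item[(M2)] Each compact subset of $\cM_P$ is mapped into $B$ for large $j$.
\item[(M3)] For each maximal cusp $q$ of the Maskit slice there are $q_j\to q$ such that $\theta_j(q_j)$ is a maximal cusp of $\cX$ for large $j$. The $z$-coordinates at $\theta_j(q_j)$, composed with $\theta_j$, converge near $q$ to the $z$-coordinates at $q$.
\end{enumerate}
For $k\in\Z^P$, let $\Theta_k(\mu)$ be the point of $\cX$ near $p$ with coordinates
$$z_c=(\tau_c+\mu_c+k_c)^{-2}\qquad(c\in P).$$

\begin{lemma}\label{magnify}
If $|k_{j,c}|\to\infty$ for every $c\in P$, then $\Theta_{k_j}$ is a magnification at $p$.
\end{lemma}

\proof
Let $\mu_j\to\mu$. If $\Theta_{k_j}(\mu_j)\in\cA$ for infinitely many $j$, then $p_{\tau+\mu}$ is discrete and faithful by Lemma \ref{limit}. So is its restriction $\rho_\mu$ to the outer surface, which is incompressible in $\hat N$. This proves (M1). Theorems \ref{glue} and \ref{fill} give (M2).

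Let $E$ be the pants decomposition of $q$. By Lemma \ref{limit}, the functions $z_{e_{k_j}}\circ\Theta_{k_j}$, $e\in E$, converge near $q$ to the coordinates $z_e$. So they are coordinates for large $j$, and they have a common zero $q_j\to q$. Theorems \ref{glue} and \ref{fill} show that $\Theta_{k_j}(q_j)\in GF(E_{k_j})$.
\qed{proof of Lemma \ref{magnify}}

Let $\psi$ be holomorphic near $p$. A linear function $\ell$ on $\cx^P$ is a {\em tangent} of $\psi$ at $p$ if
$$a_j(\psi\circ\theta_j-b_j)\to\ell$$
locally uniformly, for some magnification $\theta_j$ and constants $a_j>0$, $b_j\in\cx$. A magnification is defined by countably many conditions, so a diagonal argument gives the following closure property. Let $p_j\to p$ be maximal cusps whose pants decompositions are identified with $P$ by orientation preserving homeomorphisms of $S$. Then any limit of tangents at the $p_j$ is a tangent at $p$.

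Our aim is to show that every linear function occurs as a tangent. Twisting will change the coefficients of a tangent by real factors. To turn them we need one computation.

\begin{lemma}\label{angle}
Let $W$ be a once-punctured torus or a four-punctured sphere. The Maskit slice of $W$ has a maximal cusp $\mu_0$, with parabolic curve $d'$, at which the argument of $dz_{d'}/d\mu$ is an irrational multiple of $\pi$. Modulo $\pi$, this argument is the same for the two surfaces.
\end{lemma}

\proof
For the torus we use the generators $g(\zeta)=\zeta+2$ and $h(\zeta)=\nu+1/\zeta$ of \cite{KS}, where $\nu$ is a real affine function of $\mu$. Let $d'$ be the simple curve $g^{-1}h^3$, of slope $1/3$, and let $\nu_0$ be its cusp. We have $\tr h=-i\nu$ and
$$\tr g^{-1}h^3=iF(\nu),\qquad F(\nu)=\nu^3-2\nu^2+3\nu-2 .$$
So $F(\nu_0)=\pm2i$, and we must show that $\alpha=F'(\nu_0)$ is non-zero and that $\alpha/\bar\alpha$ is not a root of unity. Since $F$ is real, we may replace $\nu_0$ by its conjugate if necessary and assume that $F(\nu_0)=-2i$. Now
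$$F(\nu)+2i=(\nu+i)G(\nu),\qquad G(\nu)=\nu^2-(2+i)\nu+2+2i .$$
At $\nu=\pm i$ the element $h$ is elliptic, so $G(\nu_0)=0$. The discriminant $-5-4i$ of $G$ has norm $41$, so $G$ is irreducible over $\Q(i)$. The norm of $\alpha=(\nu_0+i)G'(\nu_0)$ from $\Q(i,\nu_0)$ to $\Q(i)$ is $G(-i)(5+4i)=4i(5+4i)$.

If $\alpha/\bar\alpha$ were a root of unity, then taking norms from $\Q(i,\nu_0,\bar\nu_0)$ to $\Q(i)$ would show that $(5+4i)/(5-4i)=(9+40i)/41$ is one too. This is false.

The four-punctured sphere groups are commensurable with the torus groups, and their plumbing parameter is again a real affine function of $\nu$ \cite{Kra}. The curve of a given slope is represented by the square of the corresponding element of the torus group. So the derivative only changes by a real factor.
\qed{proof of Lemma \ref{angle}}

The two groups in Lemma \ref{angle} are not Fuchsian, so the widths of their cusps have a lower bound $b>0$.

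\begin{lemma}\label{move}
Let $p$ be a maximal cusp of $\cX$, let $d\in P$, and let $W$ be the component of $S-(P-d)$ containing $d$. Let $d_k$ be the curve $d'\subset W$ twisted $k$ times about $d$. For large $k$ there are maximal cusps $p_k\to p$, with pants decompositions $(P-d)\cup d_k$, such that:
\begin{enumerate}
\item $k^{-3}dz_{d_k}(p_k)\to\lambda\,dz_d(p)$. Here $\lambda\ne0$, and $\arg\lambda$ modulo $\pi$ is a universal constant which is an irrational multiple of $\pi$.
\item $\liminf T_c(p_k)\ge T_c(p)$ for $c\in P-d$, and $\liminf T_c(p_k)\ge T_c(p)+b$ if $c$ is a boundary curve of $W$. Also $\liminf T_{d_k}(p_k)\ge b$.
\end{enumerate}
\end{lemma}

\proof
We drill only $d$. Introduce coordinates $(\mu,u)$ by
$$z_d=(\tau_d+\mu+k)^{-2},\qquad z_c=k^{-3}u_c\quad(c\ne d).$$
By Lemma \ref{limit}, $z_{d_k}(\mu,u)$ converges near $(\mu_0,0)$ to the function $f(\mu)=z_{d'}(\rho_\mu)$ of Lemma \ref{angle}. As $f'(\mu_0)\neq0$, there are $\mu_k\to\mu_0$ with $z_{d_k}(\mu_k,0)=0$. Let $p_k$ be this point. It lies in $GF((P-d)\cup d_k)$ by Theorem \ref{glue}, applied to $W$, and Theorem \ref{fill}.

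At $p_k$ we have $d\mu=-\frac12k^3(1+o(1))\,dz_d$ and $du_c=k^3dz_c$, while $\del z_{d_k}/\del u_c\to0$. This proves (1), with $\lambda=-f'(\mu_0)/2$. It also shows that $p_k$ is a maximal cusp of $\cX$.

Fixed points of loxodromic elements vary continuously. So each point of the limit set of $p_{\tau_d+\mu_0}$ is a limit of points in the limit sets of the $p_k$, and it suffices to bound the widths in $p_{\tau_d+\mu_0}$. This group contains both the group of $p$ and the group of Lemma \ref{angle}, which gives the first and last bounds in (2).

If $c$ bounds $W$, these two subgroups share a pants group containing $c$. When $c$ is normalized, the limit set of the pants group is a horizontal line, and the limit sets of the two subgroups lie on opposite sides of it. So the widths add.
\qed{proof of Lemma \ref{move}}

We call the passage from $p$ to $p_k$, with $k$ as large as needed, a {\em move} on $d$. When $W$ is a four-punctured sphere, a move changes the way in which the curve partitions the punctures of $W$. A half twist about $d$ acts on the Maskit slice of $W$ by a real translation and exchanges the two other partitions. So we may choose either of them without changing $\lambda$. Two successive moves can therefore restore the topological type of the labeled pants decomposition. We call this a {\em double move}.

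\begin{lemma}\label{turn}
Write $d\psi(p)=\sum\gamma_c\,dz_c$, and let $I=\{c\in P:\gamma_c\ne0\}$. Every linear function of the $\mu_c$, $c\in I$, is a tangent of $\psi$ at $p$.
\end{lemma}

\proof
We show that
$$\sum_c r_c\lambda^{-2m_c}\gamma_c\,\mu_c$$
is a tangent for all real $r_c$ and all integers $m_c\ge0$. We argue by induction on $\sum m_c$, at all maximal cusps at once.

Given non-zero reals $\kappa_c$, choose $k_j$ with $k_{j,c}/j\to\kappa_c$. After subtracting constants, $j^3\psi\circ\Theta_{k_j}$ converges to $-2\sum\kappa_c^{-3}\gamma_c\mu_c$. With the closure property, this settles the case $m=0$.

By Lemma \ref{move}, double moves on $d$ give maximal cusps of the same type as $p$ which converge to $p$. Along them the coefficients of $d\psi$ with $c\neq d$ converge to $\gamma_c$. Suitable real multiples of the remaining coefficient converge to $\lambda^{-2}\gamma_d$. The statement for $m$ at these cusps, and the closure property, give the statement at $p$ with $m_d$ increased by one.

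The numbers $r\lambda^{-2m}$ are dense in $\cx$, so the lemma follows.
\qed{proof of Lemma \ref{turn}}

It remains to deal with coefficients that vanish.

\begin{lemma}\label{transverse}
Let $S$ be connected and $c\in P$. The Maskit slice has a maximal cusp $q$, with pants decomposition $E$, such that $\del z_e/\del\mu_c(q)\neq0$ for every $e\in E$.
\end{lemma}

\proof
Start with a maximal cusp $q$ all of whose curves cross $c$. Call $e\in E$ {\em good} if $\del z_e/\del\mu_c(q)\ne0$. After a move with $k$ large all the curves still cross $c$. By Lemma \ref{move}(1), a good curve stays good or is replaced by a good curve. So it suffices to make a given curve $e$ good by moves on the other curves.

First, $g=\del z_e/\del\mu_c$ is not identically zero on the germ of $\{z_e=0\}$ at $q$. Otherwise the polynomial $\tr^2\rho_\mu(e)-4$ would vanish on the whole line through $q$ in the $\mu_c$-direction. Along this line the subgroups carried by $S-c$ do not change, and they have finite width at $c$. When $\Im\mu_c$ is large, Maskit's combination theorems show that every curve crossing $c$ is loxodromic. This is a contradiction.

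Now suppose that $e\in E'\subsetneq E$ and that $g$ is not identically zero on the germ $V=\{z_{e'}=0:e'\in E'\}$ at $q$. Make a move on a curve $d\in E-E'$, arriving at $q_k$. We claim that for large $k$ the function $g$ is not identically zero on the germ of $V\cap\{z_{d_k}=0\}$ at $q_k$.

Use coordinates $(z_d,z')$ on $V$ and write $g=\sum_\alpha g_\alpha(z_d)z'^\alpha$. The point $q_k$ has $z'=0$, and its coordinate $z_d$ is small and non-zero. So the homogeneous part of lowest degree of $g$ at $q_k$ is a non-zero polynomial in $z'$ alone. It is not divisible by the linear part of $z_{d_k}$, which involves $z_d$ by Lemma \ref{move}(1). Hence $z_{d_k}$ does not divide $g$, which proves the claim.

Starting from $E'=\{e\}$ and applying the claim $n-1$ times, we reach a maximal cusp where $g\ne0$.
\qed{proof of Lemma \ref{transverse}}

\begin{theorem}\label{alltangents}
Let $S$ be connected, let $p$ be a maximal cusp of a slice, and let $\psi$ be holomorphic near $p$ with $d\psi(p)\ne0$. Every neighborhood of $p$ contains a maximal cusp at which all linear functions are tangents of $\psi$.
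\end{theorem}

\proof
Among the maximal cusps in a given open neighborhood, choose $p'$ so that the set $I$ of Lemma \ref{turn} has the largest possible size $m\geq1$. We must show that $m=n$.

If not, take a curve $c\notin I$ of $p'$, and let $q$ be given by Lemma \ref{transverse}. At $q$, the $m$-dimensional space spanned by the $d\mu_{c'}$, $c'\in I$, annihilates $\del/\del\mu_c$. So it contains none of the $dz_e$, and it is not a coordinate subspace for the basis $\{dz_e\}$. A generic element $\ell$ of it therefore has more than $m$ non-zero coefficients in this basis.

By Lemma \ref{turn}, $\ell$ is a tangent of $\psi$ at $p'$. By (M3) there are maximal cusps arbitrarily near $p'$ at which $d\psi$ has more than $m$ non-zero coefficients. This contradicts the choice of $p'$.
\qed{proof of Theorem \ref{alltangents}}

\section{Peaks and traps}\label{peaks}

In this section $S$ is connected. Let $\psi$ be a holomorphic function on an open subset of a slice and let $\delta>0$. A {\em $\delta$-peak} of $\psi$ is a relatively compact open set $U$, together with a point $x\in U\cap B$, such that
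\begin{equation}\label{peak}
\begin{array}{ll}
\Re(\psi-\psi(x))<\delta&\mbox{ on }\cA\cap\overline U,\\
\Re(\psi-\psi(x))<-\delta&\mbox{ on }\cA\cap\del U .
\end{array}
\end{equation}
These conditions persist when $x$ is moved slightly. A {\em trap} for $\psi$ consists of a $\delta$-peak $(U_+,x_+)$ of $\psi$ and a $\delta$-peak $(U_-,x_-)$ of $-\psi$, with the same $\delta$, such that $\psi(x_+)=\psi(x_-)$. If we only require $\Im\psi(x_+)=\Im\psi(x_-)$, we speak of a {\em half-trap}.

In a Maskit slice, suppose that the maximum of $\Re\psi$ on $K_P\cap\overline U$ is not attained on $\del U$. Since $\cM_P$ is dense in $K_P$, the set $U$ then carries a $\delta$-peak for every small $\delta$.

\begin{lemma}\label{inherit}
Let $\ell\ne0$ be a tangent of $\psi$ at $p$. If $\ell$ has a peak, a half-trap or a trap in the Maskit slice, then $\psi$ has one in every neighborhood of $p$.
\end{lemma}

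\proof
Take the images of the sets and points under $\theta_j$, and replace $\delta$ by $\delta/a_j$. For large $j$, the inequalities (\ref{peak}) hold by (M1) and compactness. By (M2), fixed small balls about the marked points are mapped into $B$. By Hurwitz's theorem, we can restore the required equality of values by moving $x_-$ a distance that tends to zero.
\qed{proof of Lemma \ref{inherit}}

\begin{lemma}\label{wide}
For every $T$, each Maskit slice has a maximal cusp at which one curve of the pants decomposition has width at least $b/2$ and all the others have width at least $T$.
\end{lemma}

\proof
Start at any maximal cusp. As $S$ is connected, we can order its curves $e_1,\dots,e_n$ so that each $e_r$ with $r<n$ shares a pair of pants with a later curve. For $r=1,\dots,n-1$ in turn, make many double moves on that later curve. By Lemma \ref{move}(2) this makes $e_r$ as wide as we like, and it decreases the widths of $e_1,\dots,e_{r-1}$ as little as we like. Finish with a move on $e_n$.
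\qed{proof of Lemma \ref{wide}}

\begin{lemma}\label{firstpeak}
In each Maskit slice, some non-zero linear function has a peak.
\end{lemma}

\proof
Let $q$ be given by Lemma \ref{wide}, with pants decomposition $E$ and widths $T_e$. Choose $\mu^0\in\cM_E$, and set $\Lambda_e=1+\Im\mu^0_e/T_e$. There are finitely many types of pants decomposition, so we can keep $\Im\mu^0$ bounded independently of $T$. Then one $\Lambda_e$ stays bounded and the others tend to $1$ as $T\to\infty$. Fix $q$ so that
\begin{equation}\label{sum}
\sum_{e\in E}\Lambda_e^{-2}>n-1 .
\end{equation}

For small $\epsilon>0$, define real coordinates near $q$ by
$$z_e=\epsilon^2\xi_e-i\epsilon^3\eta_e ,$$
and let $U_\epsilon$ be the box $0<\xi_e<3$, $0<\eta_e<9T_e$. When $\xi_e$ is bounded away from zero,
\begin{equation}\label{root}
z_e^{-1/2}=\epsilon^{-1}\xi_e^{-1/2}+\frac{i\eta_e}{2\xi_e^{3/2}}+O(\epsilon).
\end{equation}

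We claim that if points $\rho_j\in K_P\cap\overline U_{\epsilon_j}$, with $\epsilon_j\to0$, have coordinates converging to $(\xi,\eta)$, then
\begin{equation}\label{slit}
\eta_e\ge2T_e\,\xi_e^{3/2}.
\end{equation}
We may assume that $\xi_e>0$. After passing to a subsequence, $z_e(\rho_j)^{-1/2}-k_j\to\omega$ for integers $k_j\to\infty$, where $\Im\omega=\eta_e/(2\xi_e^{3/2})$. We may also assume that the groups converge geometrically. By Lemma \ref{limit} the geometric limit contains $\zeta\mapsto\zeta+\omega$, and this element is not in the group of $q$, because $q_\omega$ is faithful.

The group of $q$ is geometrically finite, and its whole conformal boundary consists of thrice-punctured spheres. By \cite[\S 3]{ACCS}, the convex core of such an algebraic limit embeds in the geometric limit. High in the cusp, the convex hull is a vertical slab of thickness $T_e$, and it cannot overlap its translate by $\omega$. So $\Im\omega\ge T_e$, which is (\ref{slit}).

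Let $\ell_\epsilon$ be the affine function of the plumbing coordinates with $\ell_\epsilon(q)=0$ and
$$d\ell_\epsilon(q)=\sum_e\,(3\epsilon-i/T_e)\,dz_e .$$
On $\overline U_\epsilon$ we have
$$\epsilon^{-3}\Re\ell_\epsilon=\sum_e\,(3\xi_e-\eta_e/T_e)+O(\epsilon).$$
Under (\ref{slit}), each term of the sum is at most $3\xi_e-2\xi_e^{3/2}\le1$. The term is at most $0$ if $\xi_e\in\{0,3\}$ or $\eta_e\in\{0,9T_e\}$. Therefore $\epsilon^{-3}\Re\ell_\epsilon\le n-1+o(1)$ on $K_P\cap\del U_\epsilon$.

Now apply Lemma \ref{magnify} at $q$, with $k_e$ the integer nearest to $\Lambda_e/\epsilon$. For small $\epsilon$ the point $\Theta_k(\mu^0)$ lies in $\cM_P$. By (\ref{root}) its coordinates tend to $\xi_e=\Lambda_e^{-2}$ and $\eta_e=2T_e\Lambda_e^{-2}$. So it lies in $U_\epsilon$, and the value of $\epsilon^{-3}\Re\ell_\epsilon$ there tends to $\sum\Lambda_e^{-2}$. By (\ref{sum}), the maximum of $\Re\ell_\epsilon$ on $K_P\cap\overline U_\epsilon$ is not attained on $\del U_\epsilon$.
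\qed{proof of Lemma \ref{firstpeak}}

\begin{theorem}\label{trap}
Let $S$ be connected with $n\ge2$, let $p$ be a maximal cusp of a slice, and let $\psi$ be holomorphic near $p$ with $d\psi(p)\ne0$. Then $\psi$ has a trap in every neighborhood of $p$. In particular, every non-zero linear function has a trap in every Maskit slice of $S$.
\end{theorem}

\proof
Theorem \ref{alltangents} and Lemma \ref{inherit} give the following principle. Suppose that in each Maskit slice of $S$ some non-zero linear function has a peak. Then every $\psi$ as in the statement has peaks arbitrarily near $p$. The same holds for half-traps and for traps. We use this principle three times.

By Lemma \ref{firstpeak}, every $\psi$ has peaks. In any Maskit slice, let $\ell=\mu_c+\sqrt2\,\mu_d$ for two distinct curves $c,d\in P$. Translation by $\Z^P$ changes $\ell$ by a dense set of real numbers.

Both $i\ell$ and $-i\ell$ have $\delta$-peaks for all small $\delta$. Translate one of them so that the values of $\Im(i\ell)$ at the marked points nearly agree, and then move its marked point slightly so that they agree exactly. This is a half-trap for $i\ell$. Hence every $\psi$ has half-traps.

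In particular $\ell$ has a half-trap. Translating one of its peaks does not change $\Im\ell$, and it allows us to match $\Re\ell$ in the same way. This is a trap for $\ell$. Hence every $\psi$ has traps.
\qed{proof of Theorem \ref{trap}}

\section{Homotopies and self-bumping}\label{main}

We are ready for the main result.

\begin{theorem}\label{rigid}
Let $B$ and $Z$ be one of the following:
\begin{enumerate}
\item $B$ is a Bers slice of complex dimension at least two, and $Z=\overline B$.
\item $B$ is a component of the interior of $Z=AH(\pi_1(N))$, where $N$ has a boundary component of genus at least two.
\end{enumerate}
Let $V$ be open in $\overline B$ and let $H_t:V\longrightarrow Z$ be a homotopy with $H_0$ the inclusion. Then $H_t(\rho)=\rho$ for all $t$ and all $\rho\in V$ which are limits of maximal cusps in $\del B$.
\end{theorem}

\proof
By continuity it suffices to treat a maximal cusp $p\in V$, with pants decomposition $P$. Let $D\subset P$ consist of one curve from each component of $S$. For $d\in D$, Theorem \ref{trap} gives a trap for the function $\mu_d$ in the Maskit slice of that component. Let $\delta_d$ be its constant, and let $s_d$ be the value of $\mu_d$ at its two marked points. Taking products over the components, we get open sets $U_\pm\subset\U^P$ and points $x_\pm\in U_\pm\cap\cM_P$. The boundary of $U_\pm$ is a union of faces $\del_dU_\pm$, one for each factor.

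By (M1), (M2) and compactness, there is $\epsilon>0$ such that the following holds whenever all the entries of $k\in\Z^P$ are large. The points $\Theta_k(x_\pm)$ lie in $B\cap V$. If $\Theta_k(\mu)\in Z$, then for each $d\in D$
\begin{equation}\label{fence}
\begin{array}{ll}
\pm\Re(\mu_d-s_d)\le\delta_d-\epsilon&\mbox{ if }\mu\in\overline U_\pm,\\
\pm\Re(\mu_d-s_d)\le-\delta_d-\epsilon&\mbox{ if }\mu\in\del_dU_\pm .
\end{array}
\end{equation}

Fix a large $m$. Let $k_j$ have the entry $m$ at the curves of $D$ and the entry $j$ at the other curves, and set $\rho_j^\pm=\Theta_{k_j}(x_\pm)$. As $j\to\infty$, both sequences converge to the point $\sigma_m\in V$ with coordinates
$$z_d=(\tau_d+s_d+m)^{-2}\quad(d\in D),\qquad z_c=0\quad(c\notin D).$$
We claim that for large $j$ the paths $H_t(\rho_j^\pm)$ never leave the open sets $\Theta_{k_j}(U_\pm)$.

If not, then for infinitely many $j$ there is a first time $t_j$ at which one of the two paths reaches the boundary of its set. Write $H_{t_j}(\rho_j^\pm)=\Theta_{k_j}(\mu_j^\pm)$ with $\mu_j^\pm\in\overline U_\pm$. By symmetry, and after passing to a subsequence, we may assume that $t_j\to t$ and that $\mu_j^+\in\del_dU_+$ for a fixed $d$. Then (\ref{fence}) gives
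$$\Re(\mu^+_{j,d}-s_d)\le-\delta_d-\epsilon,\qquad \Re(\mu^-_{j,d}-s_d)\ge-\delta_d+\epsilon .$$
On the other hand, both points $H_{t_j}(\rho_j^\pm)$ converge to $H_t(\sigma_m)$. So their coordinates $z_d=(\tau_d+\mu^\pm_{j,d}+m)^{-2}$ have the same limit. Since $m$ is fixed and $\mu^\pm_{j,d}$ stays in a compact subset of $\U$, this forces $\mu^+_{j,d}-\mu^-_{j,d}\to0$. The contradiction proves the claim.

Letting $j\to\infty$, we see that all the coordinates of $H_t(\sigma_m)$ are $O(m^{-2})$, for every $t$. Now let $m\to\infty$. Since $\sigma_m\to p$, we obtain $H_t(p)=p$.
\qed{proof of Theorem \ref{rigid}}

\begin{cor}\label{nocw}
With $B$ and $Z$ as above, no neighborhood in $\overline B$ of a limit of maximal cusps can be contracted to a point within $Z$. Neither $\overline B$ nor $Z$ has the homotopy type of a CW complex, so neither is contractible. A homotopy equivalence between the closures of two Bers slices of dimension at least two restricts to a homeomorphism between their boundaries.
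\end{cor}

\proof
By Lemma \ref{move}, such a neighborhood contains two distinct maximal cusps in its interior. Neither can be moved, which proves the first statement.

A CW complex is locally contractible. So in a space homotopy equivalent to one, each point has a neighborhood whose inclusion is null-homotopic. This proves the second statement.

Let $f:\overline B\longrightarrow\overline{B'}$ and $g$ be homotopy inverses. By Theorem \ref{rigid} and \cite{McCusps}, $gf$ is the identity on $\del B$ and $fg$ is the identity on $\del B'$. If $f$ took $\rho\in\del B$ into $B'$, it would take a neighborhood of $\rho$ into a ball. The inclusion of this neighborhood, being homotopic to $gf$, would be null-homotopic. So $f(\del B)\subset\del B'$, and likewise $g(\del B')\subset\del B$.
\qed{proof of Corollary \ref{nocw}}

For self-bumping we only need one peak, but we need to be able to prescribe where it lies.

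\begin{lemma}\label{criterion}
Let $\sigma\in\overline B$, let $\varphi$ be continuous near $\sigma$ and let $\delta>0$. Suppose there are open sets $O_j\subset\cX$ and points $b_j\in O_j\cap B$ such that $b_j\to\sigma$, $\sigma\notin\overline O_j$, and $\Re\varphi<\Re\varphi(\sigma)-\delta$ on $\cA\cap\del O_j$. Then $B$ self-bumps at $\sigma$, and neither $\overline B$ nor $\cA$ is locally connected there.
\end{lemma}

\proof
Let $V$ be any neighborhood of $\sigma$ on which $\Re\varphi>\Re\varphi(\sigma)-\delta$. Then $O_j$ meets $V\cap\cA$ in an open and closed subset. For large $j$ this subset contains $b_j$. It omits $\sigma$, and it omits the points of $B$ that are close enough to $\sigma$. So $V\cap B$, $V\cap\overline B$ and $V\cap\cA$ are all disconnected.
\qed{proof of Lemma \ref{criterion}}

\begin{theorem}\label{ahbump}
Suppose that $\del N$ has exactly one component $S$ which is not a torus, and let $B$ be the component of the interior of $AH(\pi_1(N))$ that uniformizes $N$. Let $C\subset S$ be a non-empty multicurve which is not a pants decomposition. Then $GF(C)$ has a dense open subset at each point of which $B$ self-bumps and neither $\overline B$ nor $AH(\pi_1(N))$ is locally connected.
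\end{theorem}

\proof
Let $G$ be a small ball in $GF(C)$. Use coordinates $(\sigma,z)$ near $\overline G$, with $\sigma\in GF(C)$ and $z=(z_c)_{c\in C}$. Let $\varphi$ be a holomorphic function of $\sigma$ with $d\varphi\ne0$.

The representations $\sigma_\omega$, for $(\sigma,\omega)\in G\times\cx^C$, form a connected open set of representations of $\pi_1(\hat N)$ that are parabolic on the tori. This set contains uniformizations of $\hat N$, and for $\omega=0$ it contains unfaithful representations. So it meets the boundary of the space of uniformizations. Since the conformal boundary is connected, it contains a maximal cusp \cite{CCHS}. By Theorem \ref{trap}, the function $\varphi(\sigma)$ has a $\delta$-peak $(U,(\sigma_0,\omega_0))$ in $G\times\cx^C$.

Let $O_j$ be the image of $U$ under the map
$$(\sigma,\omega)\mapsto\big(\sigma,((\omega_c+j)^{-2})_{c\in C}\big),$$
and let $b_j$ be the image of $(\sigma_0,\omega_0)$. For large $j$, Theorem \ref{fill} gives $b_j\in B$. Lemma \ref{limit} and compactness give $\Re\varphi<\Re\varphi(\sigma_0)-\delta$ on $\cA\cap\del O_j$. So Lemma \ref{criterion} applies at $\sigma_0$. It also applies at all nearby points of $G$, since the marked point of a peak can be moved.
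\qed{proof of Theorem \ref{ahbump}}

In a Bers slice we can also allow degenerate ends. We replace them by cusps, and check that the size of the peak does not depend on the approximation.

\begin{theorem}\label{bersbump}
Let $B$ be a Bers slice and $\rho\in\del B$. If $QD(\rho)$ is not a single point, then it has a dense open subset at each point of which $B$ self-bumps and $\overline B$ is not locally connected.
\end{theorem}

\proof
Let $C_0\subset S$ be the multicurve of accidental parabolics of $\rho$. Let $Y$ be the union of the components of $S-C_0$ that face geometrically finite ends and are not pairs of pants. Both $C_0$ and $Y$ are non-empty, and $QD(\rho)=\{\rho^y:y\in\cT(Y)\}$. Every non-empty open subset of $\cT(Y)$ contains a ball $G$ on which $y\mapsto\varphi(\rho^y)$ has non-zero differential, for some linear function $\varphi$ of the quadratic differential. We will find an open subset of $G$ where Lemma \ref{criterion} applies.

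\medskip
{\em Replacing the degenerate ends.} Add to $C_0$ pants decompositions of the degenerate components which converge to their ending laminations. Call the resulting multicurves $C_j$, and let $\rho_j^y\in GF(C_j)\cap\overline B$ have conformal structure $y$ on $Y$. Then $\rho_j^y\to\rho^y$.

To see this, consider any limit in the compact set $\overline B$. It is parabolic on $C_0$, and it has the right ending laminations by the continuity of length \cite{Brock}. The Riemann maps of the components of the domain of discontinuity over $y$ form a normal family, so $y$ is part of its conformal boundary. By the ending lamination theorem \cite{BCM} the limit is $\rho^y$. The convergence is locally uniform in $y$, because the maps are holomorphic and bounded.

The restrictions of $\rho^y_j$ and $\rho^y$ to the components of $Y$ are quasifuchsian, with top structure $y$. Call their bottom structures $s_j(y)$ and $s(y)$. These are holomorphic maps $\cT(Y)\longrightarrow\cT(\overline Y)$, and $s_j\to s$. By the Schwarz lemma, curves are no longer on $s(y)$ than on $X$, so $s$ has relatively compact image. By the Earle--Hamilton argument \cite{EH}, $s$ contracts the Kobayashi metric by a uniform factor $\kappa<1$.

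\medskip
{\em A limiting slice.} After passing to a subsequence, identify all the pairs $(S,C_j)$ with one pair $(S,C)$ by homeomorphisms that are the identity on $Y$. Consider $S\times I$ with $C$ parabolic on the bottom. Its representations that are quasifuchsian on $Y$ have coordinates $(y,y^-,\mu)$. Here $y$ and $y^-$ are the top and bottom structures of the subgroups carried by $Y$, and $\mu\in\cx^C$ records the displacements along $C$. Define slices
$$\cX_j=\{y^-=s_j(y)\},\qquad\cX_\infty=\{y^-=s(y)\},$$
each with coordinates $(y,\mu)$. The restriction of $(\rho_j^y)_\omega$ to the outer surface is the point $(y,\omega-\tau_j(y))$ of $\cX_j$, for a holomorphic function $\tau_j$.

\medskip
{\em A maximal cusp of $\cX_\infty$ over $G$.} Fix $y_*\in G$ and $j$. Near $\rho_j^{y_*}$, the set $\del B$ is not contained in the union of the hypersurfaces $\{z_c=0\}$, $c\in C_j$. Otherwise, as this union does not separate, $\overline B$ would contain a whole neighborhood, including points where $c$ is elliptic. So by \cite{McCusps}, $\rho_j^{y_*}$ is a limit of maximal cusps of $B$ in which every curve of $C_j$ is loxodromic.

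The geodesics of $C_j$ in these manifolds are short, so they are unknotted and unlinked \cite{Otal}. Drill them out, keeping the conformal boundary fixed. By the drilling theorem (\cite{BB}, \cite{FPS}), the metric on the thick part changes by a biLipschitz factor that tends to $1$ with their length. Hence the subgroups carried by the bottom surfaces of the drilled manifolds converge to $\rho_j^{y_*}$. These subgroups are parabolic on $C_j$ and have bottom structure $X$. So the drilled manifolds are of the form $(\rho^y_j)_\omega$ with $y\to y_*$.

Restricting to the outer surface, we obtain for each $j$ a pants decomposition $E_j$ and a point of $\cX_j\cap GF(E_j)$ with first coordinate $y_j$, where $y_j\to y_*$. The set $GF(E_j)$ is parameterized by $y^-$, and on it $y=r_j(y^-)$ for a holomorphic map $r_j$. Thus $y_j=r_j(s_j(y_j))$.

The map $r_j\circ s$ contracts by the factor $\kappa$. So it has a fixed point within distance $d(s(y_j),s_j(y_j))/(1-\kappa)$ of $y_j$. For large $j$ this fixed point lies in $G$, and it gives a point of $\cX_\infty\cap GF(E_j)$. The intersection is transverse, because the derivative of $r_j\circ s$ does not have the eigenvalue $1$. By Theorem \ref{coords} it is a maximal cusp of $\cX_\infty$.

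\medskip
{\em Returning to the Bers slice.} By Theorem \ref{trap}, the function $\varphi(\rho^y)$ has a $\delta$-peak $(U,(y_0,\mu_0))$ in $\cX_\infty$ lying over $G$. Being discrete and faithful is a closed condition, and being a minimally parabolic uniformization is an open one. So for large $j$ the same pair is a $\delta$-peak of this function in $\cX_j$.

For each such $j$, use coordinates $(y,z)$ on the slice $\cX$ of $B$ near $\{\rho_j^y:y\in\overline G\}$, with $z=(z_c)_{c\in C_j}$. Let $O_j$ and $b_j$ be the images of $U$ and $(y_0,\mu_0)$ under the map
$$(y,\mu)\mapsto\big(y,((\tau_{j,c}(y)+\mu_c+k_j)^{-2})_{c\in C_j}\big),$$
where the integer $k_j$ is chosen very large after $j$ is fixed. By Theorems \ref{glue} and \ref{fill} we have $b_j\in B$, and we can arrange that $b_j\to\rho^{y_0}$. By Lemma \ref{limit}, and since $\varphi(\rho_j^y)\to\varphi(\rho^y)$ uniformly on $G$, we have $\Re\varphi<\Re\varphi(\rho^{y_0})-\delta/2$ on $\cA\cap\del O_j$ for large $j$. The curves of $C_0$ are not parabolic anywhere on $\overline O_j$, so $\rho^{y_0}\notin\overline O_j$.

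Lemma \ref{criterion} now applies at $\rho^{y_0}$. The same argument works for all $y$ near $y_0$.
\qed{proof of Theorem \ref{bersbump}}

Together with \cite{BBCM}, this determines which quasiconformal classes in the boundary of a Bers slice of a closed surface contain self-bumping points: exactly those that are not rigid. It does not decide what happens at every individual point of a non-rigid class.

When the conformal boundary is disconnected, maximal cusps need not be dense in $\del B$, and Theorem \ref{rigid} fixes only part of the boundary. For manifolds without boundary tori this part includes every group whose limit set is the whole sphere \cite{CCHS}. We expect the rest to be fixed as well.

\begin{Conjecture}
If $N$ has a boundary component of genus at least two, then every self-map of $AH(\pi_1(N))$ which is homotopic to the identity fixes each point that is not in the interior.
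\end{Conjecture}

\end{document}
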